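\documentclass[11pt, reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage[a4paper, margin=2.5cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ex}{ex}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Hamiltonicity is as resilient as connectivity and matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Every Hamiltonian graph is connected and has a perfect fractional matching.
  We show that resilient versions of these two conditions are also sufficient.
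  Let $G$ be a graph with $n$ vertices and maximum degree at most $d$, where
  $d \geq (\eps^{-1}\log n)^C$. If every subgraph of $G$ in which each vertex
  loses at most $\eps d$ neighbours is connected and has a perfect fractional
  matching, then $G$ is Hamiltonian. No expansion is assumed. Consequently, in
  every graph with comparable and at least polylogarithmic degrees, the local
  resilience of Hamiltonicity (with vertex deletions allowed) is asymptotically
  the smaller of the resiliences of these two properties. The same holds for
  partitions into $k$ cycles. The method also gives a Dirac theorem for graphs
  with a forbidden subgraph. For instance, the minimum degree that forces a
  Hamilton cycle in a $C_4$-free graph is $(1+o(1))\sqrt{n/2}$.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Dirac~\cite{Dirac}, a graph with $n \geq 3$ vertices is
Hamiltonian as soon as its minimum degree reaches $n/2$. Just below this bound
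two things can go wrong. The graph may be disconnected, or it may have no
\emph{perfect fractional matching}, that is, no assignment of non-negative
weights to the edges such that the weights at each vertex sum to one. It is a
recurring experience, discussed for example by M\"uyesser~\cite{Mu}, that
natural conditions which exclude obstructions of these two kinds also force a
Hamilton cycle. For dense graphs there are general theorems to this effect, such
as those of K\"uhn, Osthus, and Treglown~\cite{KOT} and of Lang and
Sanhueza-Matamala~\cite{LSM}.

In sparse graphs, the role of the minimum degree is played by the \emph{local
resilience} of Sudakov and Vu~\cite{SV}: what proportion of the edges at each
vertex of a host graph can an adversary delete without destroying a given
property? For Hamiltonicity the answer is $1/2-o(1)$ in random
graphs~\cite{LS,MoRes,NST}, in strong spectral expanders~\cite{SV,DKL}, and in
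large powers of cycles~\cite{LMSS}. Mousset, \v{S}kori\'c, and
Truji\'c~\cite{MST} went beyond $1/2$ by allowing several cycles. Call a graph
\emph{$(p,\beta)$-sparse} if $e(X,Y) \leq p|X||Y|+\beta\sqrt{|X||Y|}$ for all
vertex sets $X$ and $Y$. They proved the following version of a theorem of
Kouider and Lonc~\cite{KL}.

\begin{theorem}[\cite{MST}]\label{thm:MST}
  Given $k \geq 2$ and $\alpha>0$, there is $\eta>0$ such that, if $n$ is large
  and $\beta \leq \eta np/\log^3 n$, then $k-1$ cycles suffice to cover the
  vertices of any $(p,\beta)$-sparse $n$-vertex graph with minimum degree at
  least $(1/k+\alpha)np$.
\end{theorem}

In each of these results the constant is dictated by connectivity or by
matchings. Each proof, however, depends on a special feature of the host: it
expands, or it splits into boundedly many expanders, or it has a known geometry.
Our main result says that no such feature is needed.

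\begin{definition}[$r$-resilient]
  A graph $G$ has a property \emph{$r$-resiliently} if the property holds in
  every non-empty, not necessarily spanning, subgraph $G' \subseteq G$ such that
  $\deg_{G'}(v) \geq \deg_G(v)-r$ for all $v \in V(G')$.
\end{definition}

\begin{theorem}\label{thm:main}
  There is a constant $C$ such that the following holds for all integers $n \geq
  3$ and $k \geq 1$ and all $\eps \in (0,1)$. Let $G$ be a graph with at most
  $n$ vertices and maximum degree at most $d$, where $d \geq (k\eps^{-1}\log
  n)^C$. Suppose that, $\eps d$-resiliently, $G$ has a perfect fractional
  matching and at most $k$ components. Then $V(G)$ can be partitioned into at
  most $k$ cycles. In particular, if $k=1$, then $G$ is Hamiltonian.
\end{theorem}

A graph that can be partitioned into at most $k$ cycles has both of the assumed
properties, so only the slack $\eps d$ separates the hypothesis from a necessary
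condition. The hypothesis does not force expansion: the $(d/2)$-th power of a
long cycle satisfies it with $k=1$ and $\eps=1/20$.

It is essential that vertices may be deleted. Two cliques of order $d/2+1$ that
share a vertex stay connected and keep a perfect fractional matching when up to
$d/5$ edges are removed at each vertex, but they have no Hamilton cycle. Some
control of the maximum degree is needed as well. The join of an independent set
of size $s$ with $s+1$ disjoint copies of $K_s$ is not Hamiltonian, although for
large $s$ both properties hold in every subgraph whose vertices keep nine tenths
of their neighbours.

Theorem~\ref{thm:main} reduces the local resilience of Hamiltonicity in a
general host to two much simpler questions. Let $\res(G,\mathcal P)$ be the
infimum of all $\rho \in [0,1]$ for which some non-empty subgraph $G'$ with
$\deg_{G'}(v) \geq (1-\rho)\deg_G(v)$ for all $v \in V(G')$ lacks the property
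$\mathcal P$ (and $1$ if there is no such $\rho$). The definition in~\cite{SV}
admits only spanning subgraphs, so lower bounds on $\res$ apply to it too. Write
$\mathcal H_k$, $\mathcal C_k$, and $\mathcal M$ for the properties of having a
partition into at most $k$ cycles, at most $k$ components, and a perfect
fractional matching.

\begin{corollary}\label{cor:res}
  Let $\eps \in (0,1)$ and let $G$ have $n \geq 3$ vertices, minimum degree
  $\delta>0$, and maximum degree $\Delta$. If $\delta \geq
  (k\eps^{-1}(\Delta/\delta)\log n)^C$, then
  \[
    0 \leq \min\{\res(G,\mathcal C_k),\res(G,\mathcal M)\}
    -\res(G,\mathcal H_k) \leq \eps.
  \]
\end{corollary}

The first inequality is trivial. For the second, let $\rho+\eps$ be smaller than
the minimum. Every subgraph $G'$ admitted for $\rho$ then has $\mathcal C_k$ and
$\mathcal M$ $\eps\delta$-resiliently, and Theorem~\ref{thm:main} applies to it
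with $\Delta$ (as $d$) and $\eps\delta/\Delta$ (as $\eps$).

Our second theorem has no restriction on the maximum degree. It shows that, up
to a factor $1+o(1)$, the number $n/2$ in Dirac's theorem may be replaced by the
largest average degree that occurs inside or between sets of at most $n/2$
vertices.

\begin{theorem}\label{thm:local}
  There is a constant $C$ such that the following holds for all $n \geq 3$,
  $\eps \in (0,1)$, and $\delta \geq (\eps^{-1}\log n)^C$. Let $G$ be an
  $n$-vertex graph with minimum degree at least $\delta$. Suppose that
  \[
    e_G(X,Y) \leq (1-\eps)\delta|X|
  \]
  whenever $X,Y \subseteq V(G)$ are equal or disjoint and $|X|=|Y| \leq n/2$.
  Then $G$ is Hamiltonian.
\end{theorem}

In a $(p,\beta)$-sparse graph, minimum degree $(1+\eps)(np/2+\beta)$ therefore
suffices for any $\beta$, provided it is a large enough power of $\log n$. In
this range we recover the case $k=2$ of Theorem~\ref{thm:MST}. More importantly,
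the hypothesis of Theorem~\ref{thm:local} can be checked with no
pseudorandomness at all. Let $\ex(m,H)$ be the Tur\'an number of $H$, let
$z(m,H)$ be the largest number of edges in an $H$-free bipartite graph with two
parts of size $m$, and put
\[
  d_H(n)=\max_{1 \leq m \leq n/2} \frac{\max\{2\ex(m,H),\,z(m,H)\}}{m}.
\]

\begin{corollary}\label{cor:H}
  Let $H$ be a graph containing a cycle and let $\eps>0$. For all sufficiently
  large $n$, every $H$-free $n$-vertex graph with minimum degree at least
  $(1+\eps)d_H(n)$ is Hamiltonian. Moreover, the largest minimum degree of a
  non-Hamiltonian $H$-free $n$-vertex graph is
  \[
    (1+o(1))\sqrt{(t-1)n/2} \ \text{ if } H=K_{2,t},\ t \geq 2,
    \qquad\text{and}\qquad
    (1+o(1))(n/2)^{2/3} \ \text{ if } H=K_{3,3}.
  \]
\end{corollary}

The closest earlier results on sparse graphs concern expanders. Dragani\'c,
Montgomery, Munh\'a Correia, Pokrovskiy, and Sudakov~\cite{DMMPS} proved that
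sufficiently strong expanders are Hamiltonian. Brada\v{c} and Janzer~\cite{BJ},
and then M\"uyesser~\cite{Mu}, proved this for $(n,d,\lambda)$-graphs with
$\lambda \leq (1-\eps)d$ and $d \geq (\eps^{-1}\log n)^{O(1)}$. Up to the value
of the exponent, this last statement is a special case of
Theorem~\ref{thm:local}, by the expander mixing lemma. The recently announced
proof of Chv\'atal's toughness conjecture~\cite{Tough} concerns graphs of large
toughness, whereas ours may have toughness arbitrarily close to one.

We mention two things that we do not prove. First, we do not know whether the
factor $\log n$ in Theorem~\ref{thm:main} can be removed. Second, our cycles are
disjoint, so the matching condition is unavoidable, and we do not recover
Theorem~\ref{thm:MST} for $k \geq 3$, where the cycles may overlap.

\subsection{Methods and techniques}

Both theorems are deduced from a statement about edge weights
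(Theorem~\ref{thm:weighted}). Resilience of fractional matchings is turned into
a lower bound on the least eigenvalue of the weighted adjacency matrix. This
bound allows us to correct small errors in the weighted degrees by changing each
weight by a small factor, whether or not the graph expands. Resilience of
connectivity is turned into a polylogarithmic lower bound on the weight of every
cut between large sets. This is very little, since both sides of the cut may
have linear size.

In the absence of expansion we cannot route paths between distant vertices, and
so we cannot build a single absorber as in~\cite{MST,BJ}. Instead, we look for a
connected spanning subgraph that is a $2$-factor except at certain gadgets,
called switches, each of which can merge two cycles. Switches are built in small
expanding pieces, of which there may be any number. All questions of balance and
parity between different regions of the graph are postponed to the last step.
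There they are settled together by one perfect matching on a random set of
vertices, which we obtain from Edmonds' description of the perfect matching
polytope.

Several ingredients are adapted from earlier work. Switches are comparators in
the sense of~\cite{HMMP,Mu}, shaped like the absorbers of
Montgomery~\cite{MoTrees}. Our Connecting Lemma is a weighted form of the one
in~\cite{Mu} and, like that of~\cite{MST}, rests on Haxell's criterion.
Inheritance of spectral bounds by random vertex sets appears in~\cite{FHMV,Mu},
and sprinkling arguments for their connectivity in~\cite{CGGHK,CHS}. Path covers
built from matchings between random layers go back to~\cite{KMS}; see
also~\cite{BJ}.

\subsection{Organisation of the paper}

Section~\ref{sec:prelim} introduces weightings and collects standard tools. In
Section~\ref{sec:main} we reduce Theorem~\ref{thm:main} to its weighted form,
state five key lemmas, and prove the weighted form from them. The lemmas are
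proved in Sections~\ref{sec:inherit}--\ref{sec:cover}. Section~\ref{sec:local}
contains the proofs of Theorem~\ref{thm:local} and Corollary~\ref{cor:H}.

\subsection{Notation}

For vertex sets $X$ and $Y$, the number of pairs $(x,y) \in X \times Y$ with $xy
\in E(G)$ is $e_G(X,Y)$. Logarithms are natural unless a base is shown, and
$\|\cdot\|$ is the Euclidean norm or the associated operator norm. A
\emph{$q$-random} subset contains each element independently with probability
$q$.

Throughout, $L$ is an integer larger than a suitable absolute constant, and
\emph{all vertex sets have at most $e^L$ elements}. Asymptotic notation in
Sections~\ref{sec:prelim}--\ref{sec:cover} refers to $L \to \infty$. An event
holds \emph{w.v.h.p.}\ (with very high probability) if it fails with probability
$e^{-\omega(L)}$. Any $e^{O(L)}$ such events, with a common bound, hold
simultaneously w.v.h.p. We have not optimised the powers of $L$.

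\section{Weightings and other preliminaries}\label{sec:prelim}

A \emph{weighting} on $V$ is a symmetric function $w \colon V \times V \to
[0,\infty)$ that vanishes on the diagonal. Its \emph{support} is the graph on
$V$ formed by the pairs of positive weight. We write $w(X,Y)=\sum_{x \in X,y \in
Y}w(x,y)$, call $w(v)=w(v,V)$ the \emph{degree} of $v$, and denote the
restriction of $w$ to $U \subseteq V$ by $w[U]$. For $f \in \R^V$, let
\[
  Q_w^{\pm}(f)=\sum_{\{u,v\} \subseteq V} w(u,v)\big(f(u) \pm f(v)\big)^2 .
\]
If $f \in \R^U$ is extended to $V$ by zeros, then
\begin{equation}\label{eq:restrict}
  Q_w^+(f)=Q_{w[U]}^+(f)+\sum_{v \in U} w(v,V \setminus U)f(v)^2 .
\end{equation}

\begin{definition}[good weighting]
  A weighting $w$ on a non-empty set $V$ is \emph{good} if
  \begin{enumerate}[label=(W\arabic*)]
    \item\label{W1} $w(u,v) \leq L^{-100}$ for all $u,v \in V$,
    \item\label{W2} $|w(v)-1| \leq L^{-4}$ for all $v \in V$,
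    \item\label{W3} $Q_w^+(f) \geq L^{-1}\|f\|^2$ for all $f \in \R^V$, and
    \item\label{W4} $w(X,V \setminus X) \geq L^{30}$ whenever $|X|,|V \setminus
      X| \geq L^{40}$.
  \end{enumerate}
\end{definition}

Conditions \ref{W1} and \ref{W2} imply $w(X,V \setminus X) \geq |X|/2$ whenever
$|X| \leq L^{40}$. Thus a good weighting satisfies, for every $X \subseteq V$,
\begin{equation}\label{eq:cuts}
  w(X,V \setminus X) \geq \min\{|X|/2,\ |V \setminus X|/2,\ L^{30}\}.
\end{equation}

The next lemma converts freedom in the choice of degrees into a bound such as
\ref{W3}. The calculation is familiar from proofs of Cheeger-type inequalities
(see~\cite{Trev}).

\begin{lemma}\label{lem:sign}
  Let $s \in \{1,-1\}$, $\alpha>0$, and $g \in \R^V$. Let $A$ and $A'$ be
  non-negative $V \times V$ matrices with all row and column sums at most $2$.
  Suppose that the row sums $r(v)$ and column sums $c(v)$ of $A-A'$ satisfy
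  $r(v)g(v) \geq \alpha|g(v)|$ and $s\,c(v)g(v) \geq \alpha|g(v)|$ for all $v$.
  Then
  \[
    \sum_{(u,v) \in V \times V}(A+A')_{uv}\big(g(u)+sg(v)\big)^2 \geq
    \alpha^2\|g\|^2/4 .
  \]
\end{lemma}
\begin{proof}
  Denote the sum by $\Sigma$ and let $h(v)=g(v)|g(v)|$. Checking the possible
  signs gives $|h(u)+sh(v)| \leq |g(u)+sg(v)|\,(|g(u)|+|g(v)|)$. By the
  Cauchy--Schwarz inequality,
  \[
    2\alpha\|g\|^2 \leq \sum_{u,v}(A-A')_{uv}\big(h(u)+sh(v)\big)
    \leq \Sigma^{1/2}\Big(\sum_{u,v}(A+A')_{uv}(|g(u)|+|g(v)|)^2\Big)^{1/2}
    \leq 4\Sigma^{1/2}\|g\|. \qedhere
  \]
\end{proof}

\subsection{Concentration}

We use Chernoff's inequality in the following form. If $Z$ is a sum of
independent random variables with values in $[0,a]$, $\E Z \leq \mu$, and $0<\xi
\leq 1$, then $\Pr[|Z-\E Z| \geq \xi\mu] \leq 2e^{-\xi^2\mu/(3a)}$. We also need
its matrix version.

\begin{theorem}[{Tropp~\cite[Theorem 1.1]{Tropp}}]\label{thm:tropp}
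  Let $Z$ be a sum of independent positive semidefinite $m \times m$ matrices,
  each of norm at most $a$. If $\|\E Z\| \leq \mu$ and $0<\xi \leq 1$, then
  $\Pr[\|Z\| \geq (1+\xi)\mu] \leq me^{-\xi^2\mu/(3a)}$.
\end{theorem}

The case $\|\E Z\|<\mu$ follows from the case of equality by adding small
deterministic multiples of the identity.

\subsection{Matchings}

Besides Hall's theorem and the max-flow min-cut theorem, we use two facts that
can be found in~\cite{LP}. A graph with a perfect fractional matching has one
whose support has maximum degree at most two. If a bipartite graph has a
matching covering a subset $P$ of one side and a matching covering a subset $P'$
of the other, then it has a matching covering $P \cup P'$ (the
Mendelsohn--Dulmage theorem). Finally, we need the following two results.

\begin{theorem}[Edmonds~\cite{Ed}]\label{thm:edmonds}
  Let $x$ be a weighting on $V$ with all degrees equal to $1$. If $x(Y,V
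  \setminus Y) \geq 1$ for every $Y \subseteq V$ of odd size, then the support
  of $x$ has a perfect matching.
\end{theorem}

\begin{theorem}[Haxell~\cite{Hax}]\label{thm:haxell}
  Consider a hypergraph on the disjoint union $A \cup B$ in which every edge has
  one vertex in $A$ and between $1$ and $\ell$ vertices in $B$. Suppose that for
  every non-empty $I \subseteq A$ and every $Y \subseteq B$ with $|Y| \leq
  2\ell|I|$, some edge meets $I$ and avoids $Y$. Then some family of disjoint
  edges covers $A$.
\end{theorem}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

The following is the weighted form of our main result.

\begin{theorem}\label{thm:weighted}
  The support of every good weighting is Hamiltonian.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Write $V=V(G)$. Since $k\eps^{-1}\log n \geq \log 3>1$, for large $C$ we can
  choose a large integer $L \geq \max\{\log n,10^5k\eps^{-4}\}$ with $d \geq
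  L^{110}$. A single vertex has no perfect fractional matching, so $G$ has
  minimum degree greater than $\eps d$.

  \begin{claim}\label{cl:b}
    For every $b \in [1-\eps/4,1]^V$ there is a weighting $x_b$, supported on
    $G$, with all weights at most $4/(\eps d)$ and with $b(v)-L^{-11} \leq x_b(v)
    \leq b(v)$ for all $v \in V$.
  \end{claim}
  \begin{proof}
    Put each $v$ in a set $Z$ independently with probability $1-b(v)$. With
    probability at least $1-L^{-11}$, no vertex has more than $\eps d/2$
    neighbours in $Z$. In that case, choose $t=\lceil \eps d/4 \rceil$ perfect
    fractional matchings of $G-Z$ one after another, with edge-disjoint supports
    of maximum degree at most two. This is possible because before each choice
    every remaining vertex has lost at most $\eps d/2+2(t-1) \leq \eps d$
    neighbours. Let $x$ be their average, and let $x=0$ if $Z$ is not as
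    described. Then $x_b=\E x$ is as required.
  \end{proof}

  Given $f \in \R^V$, let $b$ be $1$ where $f \geq 0$ and $1-\eps/4$ elsewhere,
  and let $b'$ be defined the other way round. Lemma~\ref{lem:sign} with $x_b$
  (as $A$), $x_{b'}$ (as $A'$), $s=1$, and $\alpha=\eps/5$ gives
  \[
    \frac{16}{\eps d}\sum_{uv \in E(G)}\big(f(u)+f(v)\big)^2 \geq
    \frac{\eps^2}{100}\|f\|^2 .
  \]
  Now give every edge of $G$ weight $\eps/(4d)$ and add the weighting $x_b$ for
  $b(v)=1-\eps\deg_G(v)/(4d)$. The resulting weighting $w_0$ has weights at most
  $L^{-108}$ and degrees in $[1-L^{-11},1]$, and
  \begin{equation}\label{eq:w0}
    Q^+_{w_0}(f) \geq \eps^4\|f\|^2/6400 \geq 15L^{-1}\|f\|^2
    \qquad\text{for all } f \in \R^V .
  \end{equation}

  Consider partitions $V=V_1 \cup \dots \cup V_j$ with $j \leq k+1$ in which
  every part has at least $L^{40}$ vertices and the \emph{crossing} edges (those
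  between different parts) have total weight at most $(j-1)L^{30}$. The trivial
  partition is one of them. Choose one with $j$ as large as possible and,
  subject to this, with the smallest crossing weight.

  We first show that $j \leq k$. There are at most $4kL^{30}d/\eps$ crossing
  edges, so at most $16kL^{30}/\eps^2 \leq L^{31}$ vertices lie in more than
  $\eps d/2$ of them. Delete these vertices and all crossing edges. Every
  remaining vertex loses at most $\eps d/2+L^{31} \leq \eps d$ neighbours, and
  every part retains a vertex. The resulting graph has at least $j$ components,
  and hence $j \leq k$.

  It remains to find a good weighting supported on $G[V_i]$ for each $i$. As
  $j \leq k$ is maximal, $w_0[V_i]$ satisfies \ref{W4}. No part has exactly
  $L^{40}$ vertices, since weight at least $L^{40}/2$ would leave it. So moving
  a single vertex to another part cannot decrease the crossing weight, and
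  $w_0(v,V_i) \geq w_0(v)/j \geq 1/(2k)$ for all $v \in V_i$.

  Let $Z=\{v \in V_i : w_0(v,V \setminus V_i)>L^{-5}\}$, so that $|Z| \leq
  kL^{35} \leq L^{36}$. For $z \in Z$, the number $a(z)=w_0(z,V_i \setminus Z)$
  lies in $[1/(3k),1]$. Obtain $w$ from $w_0[V_i]$ by dividing the weight of
  each pair $zv$ with $z \in Z$ and $v \in V_i \setminus Z$ by $a(z)$. Then
  $w_0[V_i] \leq w \leq L^{-107}$, and so \ref{W1} and \ref{W4} hold. Moreover,
  $w(v,Z) \leq L^{-70}$ for all $v \in V_i$ and $w(z,V_i \setminus Z)=1$ for all
  $z \in Z$, which gives \ref{W2}. For $f \in \R^{V_i}$, averaging the
  inequality $f(z)^2 \leq 2(f(z)+f(v))^2+2f(v)^2$ with weights $w(z,v)$ over $v
  \in V_i \setminus Z$ yields
  \[
    \sum_{z \in Z}f(z)^2 \leq 2Q_w^+(f)+2L^{-70}\|f\|^2 .
  \]
  Together with \eqref{eq:restrict} and \eqref{eq:w0}, this shows that
  \[
    15L^{-1}\|f\|^2 \leq Q_w^+(f)+L^{-5}\|f\|^2+\sum_{z \in Z}f(z)^2
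    \leq 3Q_w^+(f)+2L^{-5}\|f\|^2 .
  \]
  Hence \ref{W3} holds, and $G[V_i]$ is Hamiltonian by
  Theorem~\ref{thm:weighted}.
\end{proof}

We turn to Theorem~\ref{thm:weighted}, starting with the structure that we aim
to find.

\begin{definition}[switch, network]
  A \emph{switch} consists of a cycle of length $2h \geq 4$, with vertices $x_i$
  ($i \in \mathbb Z_{2h}$) in cyclic order, and of an $x_ix_{-i}$-path for each
  $1 \leq i \leq h-2$. These paths, the \emph{rungs}, are pairwise disjoint and
  meet the cycle only in their ends. The four vertices $x_0$, $x_{h-1}$, $x_h$,
  and $x_{h+1}$ are the \emph{terminals}.

  A \emph{network} is a graph with a specified family of vertex-disjoint
  switches, in which the vertices on the cycles of these switches have degree
  three and all other vertices have degree one or two. The vertices of degree
  one are its \emph{ports}.
\end{definition}

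A network has an even number of vertices of degree three, and therefore an even
number of ports.

\begin{lemma}\label{lem:merge}
  A connected network without ports is Hamiltonian.
\end{lemma}
\begin{proof}
  Deleting one of the two perfect matchings of the cycle of a switch leaves two
  paths that partition the vertices of the switch. One runs from $x_0$ through
  all the rungs to $x_{h-1}$ or $x_{h+1}$. The other is the edge joining the
  remaining two terminals. The reflection $i \mapsto -i$ exchanges the two
  matchings, so the two choices pair the terminals differently.

  Making such a choice in every switch leaves a $2$-factor of the network.
  Choose one with as few cycles as possible. If the two paths of some switch lay
  on different cycles, then changing the choice in that switch would merge these
  cycles and affect no other. So each switch has all its vertices on one cycle,
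  and no edge of the network joins two different cycles. By connectivity, there
  is only one cycle.
\end{proof}

We now state the key lemmas. The first describes what a random set of vertices
retains of a good weighting. It is proved in Section~\ref{sec:inherit}.

\begin{lemma}[Inheritance Lemma]\label{lem:inherit}
  Let $w$ be a good weighting on $V$ and let $R \subseteq V$ be $q$-random,
  where $q \geq L^{-30}$. Then w.v.h.p.
  \begin{enumerate}[(i)]
    \item\label{I1} $|w(v,R)-q| \leq 2L^{-4}q$ for all $v \in V$,
    \item\label{I2} $Q^+_{w[R]}(f) \geq \frac34 qL^{-1}\|f\|^2$ for all $f \in
      \R^R$, and
    \item\label{I3} if $q=L^{-26}$, then the support of $w[R]$ has a spanning
      tree of maximum degree at most $L^4$.
  \end{enumerate}
\end{lemma}

Put $\phi=1/(12L)$. A set $X$ is an \emph{expander} for $w$ if $|X| \geq 2$ and
$w(Y,X \setminus Y) \geq \phi|Y|$ for all $Y \subseteq X$ with $|Y| \leq |X|/2$.
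Inside an expander we can connect prescribed pairs, as we show in
Section~\ref{sec:connect}.

\begin{lemma}[Connecting Lemma]\label{lem:connect}
  Let $X$ be an expander for a weighting $w$ with degrees at most $2$. Let $T
  \subseteq X$ satisfy $w(v,T) \leq 5L^{-6}$ for all $v \in X$. For every
  partition of $T$ into pairs, the support of $w$ contains vertex-disjoint paths
  joining these pairs, with non-empty interiors in $X \setminus T$.
\end{lemma}

This is used in Section~\ref{sec:network} to turn almost all of a given sparse
set into the ports of large networks. Note that the next lemma assumes no
connectivity.

\begin{lemma}[Network Lemma]\label{lem:network}
  Let $w$ be a weighting on a non-empty set $W$ with degrees in $[7/8,2]$ and
  weights at most $L^{-90}$. Then there are disjoint sets $X_1,\dots,X_m
  \subseteq W$, each of size at least $L^{80}$, with the following property.
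  Suppose that $S \subseteq W$ satisfies $w(v,S) \leq 2L^{-11}$ for all $v \in
  W$ and $|S \cap X_j| \geq 5$ for all $j$, and let $s_j \in S \cap X_j$. Then
  the support of $w$ contains vertex-disjoint connected networks $H_1,\dots,H_m$
  whose sets of ports $S_1,\dots,S_m$ satisfy
  \[
    (S \cap X_j) \setminus \{s_j\} \subseteq S_j \quad\text{for all } j,
    \qquad
    S \setminus \{s_1,\dots,s_m\} \subseteq S_1 \cup \dots \cup S_m \subseteq S.
  \]
\end{lemma}

The last two lemmas, proved in Section~\ref{sec:cover}, show how \ref{W3} is
used.

\begin{lemma}[Balancing Lemma]\label{lem:balance}
  Let $w$ be a weighting on $V$ with $Q_w^+(f) \geq \|f\|^2/(2L)$ for all $f$,
  and let $b \in \R^V$. If $|w(v)-1| \leq L^{-3}$ and $|b(v)-1| \leq L^{-3}$ for
  all $v$, then there is a weighting $x$ with $w/2 \leq x \leq 2w$ and
  $x(v)=b(v)$ for all $v$.
\end{lemma}

\begin{lemma}[Covering Lemma]\label{lem:cover}
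  Let $w$ be a good weighting on $V$, and let $V' \subseteq V$ satisfy $w(v,V
  \setminus V') \leq 2L^{-4}$ for all $v \in V$. Then $V'$ can be partitioned
  into paths in the support of $w$ (possibly single vertices) whose set of ends
  $F$ satisfies $w(v,F) \leq 8L^{-27}$ for all $v \in V$.
\end{lemma}

\subsection{Overview}

We take random sets $S \subseteq W \subseteq V$ and build networks inside $W$
whose ports make up almost all of $S$. We then add edges in three steps, using
each port exactly once. A few edges between ports join the networks into one. A
few more attach a system of paths that covers the rest of the graph. The ports
that are left still form most of the random set $S$, and we show that they have
a perfect matching. Lemma~\ref{lem:merge} then applies. Connectivity enters
through many disjoint trees of small degree in $S$, which we use both to join
the networks and to verify Edmonds' condition.

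\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
  Let $w$ be a good weighting on $V$. All edges below are taken from its
  support. Let $W$ be an $L^{-4}$-random subset of $V$ and let $S$ be an
  $L^{-11}$-random subset of $W$. Colour the vertices of $S$ independently and
  uniformly with $L^{11}$ colours, and denote the colour classes by $R_i$. As
  subsets of $V$, the set $S$ is $L^{-15}$-random and each $R_i$ is
  $L^{-26}$-random. Hence w.v.h.p.\ the Inheritance Lemma holds for $W$, for
  $S$, and for every $R_i$. Let $T_i$ be the tree that it provides on $R_i$.

  By part~\ref{I1} for $W$, the Network Lemma applies to $L^4w[W]$ and gives
  sets $X_1,\dots,X_m$ that depend only on $W$. Given $W$, the probability that
  $X_j \cap R_i$ is empty is at most $(1-L^{-22})^{L^{80}}$. So we may fix an
  outcome in which, in addition, every $X_j$ meets every $R_i$. We have
  $L^4w(v,S) \leq 2L^{-11}$ for all $v$. Choose $s_j \in X_j \cap R_1$, let
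  $H_1,\dots,H_m$ be the resulting networks, and let $H$ be their union. All
  ports of $H$ lie in $S$, every vertex of $S \setminus R_1$ is a port, and each
  $H_j$ has a port in every $R_i$ with $i \geq 2$.

  \subsubsection*{Joining the networks}
  For $i=3,\dots,L^6$ in turn we add to $H$ a matching from $T_i$. Suppose that
  the current graph has $c$ components. The tree $T_i$ meets all of them and has
  no other vertices, so it contains $c-1$ edges whose addition would make the
  graph connected. These edges form a forest of maximum degree at most $L^4$,
  which is a union of $L^4$ matchings. Adding the largest of these multiplies
  $c-1$ by a factor of at most $1-L^{-4}$. Since $e^L(1-L^{-4})^{L^6-2}<1$, we
  end with a connected graph. It is a network, because the trees are disjoint
  and so no port was used twice.

  \subsubsection*{Covering the other vertices}
  As $V(H) \subseteq W$, the Covering Lemma applies to $V'=V \setminus V(H)$.
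  Let $F$ be the set of ends of the paths. Every $v \in F$ has $w(v,R_2) \geq
  L^{-26}/2$, and every $s \in R_2$ has $w(s,F) \leq 8L^{-27}$. Thus each $F'
  \subseteq F$ has at least $L|F'|/16 \geq 2|F'|$ neighbours in $R_2$. By Hall's
  theorem we can join both ends of each path to ports in $R_2$, using no port
  twice (a path with one vertex is joined to two ports). We obtain a connected
  network $K$ with vertex set $V$. Its set of ports $S'$ has even size and
  satisfies
  \[
    S \setminus (R_1 \cup \dots \cup R_{L^6}) \subseteq S' \subseteq S .
  \]

  \subsubsection*{Matching the remaining ports}
  Let $w'=L^{15}w[S']$. For every $v$ we have $L^{15}w(v,S \setminus S') \leq
  2L^{-5}$. By parts~\ref{I1} and~\ref{I2} for $S$ and by \eqref{eq:restrict},
  the degrees of $w'$ are within $3L^{-4}$ of $1$, and $Q^+_{w'}(f) \geq
  \|f\|^2/(2L)$ for all $f$.

  Let $y$ give weight $L^{-8}$ to each edge of the $L^8$ trees $T_i$ with $L^6<i
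  \leq L^6+L^8$. These trees are disjoint and lie in $S'$, and $y(v) \leq
  L^{-4}$ for all $v$. The Balancing Lemma gives a weighting $x$ on $S'$ with
  $w'/2 \leq x \leq 2w'$ and $x(v)=1-y(v)$ for all $v$.

  We check that $x+y$ satisfies the condition of Theorem~\ref{thm:edmonds}. Let
  $Y \subseteq S'$ have odd size. Then so does $Y'=S' \setminus Y$, and we may
  assume that $|Y| \leq |Y'|$. The case $|Y|=1$ is clear. If $3 \leq |Y| \leq
  L^{12}$, then, as the weights of $x$ are at most $2L^{-85}$,
  \[
    x(Y,Y') \geq |Y|(1-L^{-4}-2L^{-73}) \geq 1 .
  \]
  Suppose that $|Y|>L^{12}$. If each of the $L^8$ trees meets both $Y$ and $Y'$,
  then $y(Y,Y') \geq 1$. Otherwise one of them has its vertex set $R_i$ entirely
  on one side. Every vertex $v$ on the other side has $x(v,R_i) \geq L^{-11}/4$
  by part~\ref{I1} for $R_i$, and so $x(Y,Y') \geq L/4$.

  Therefore $S'$ has a perfect matching. None of its edges is in $K$, as $K$ is
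  connected and has more than two vertices. Adding it to $K$ gives a connected
  spanning network without ports, and Lemma~\ref{lem:merge} completes the proof.
\end{proof}

\section{The Inheritance Lemma}\label{sec:inherit}

\begin{proof}[Proof of Lemma~\ref{lem:inherit}]
  Part~\ref{I1} follows from \ref{W1}, \ref{W2}, and Chernoff's inequality with
  $\xi=L^{-4}/2$.

  For part~\ref{I2}, let $A$ be the matrix of $w$. By \ref{W2} and \ref{W3},
  \[
    f^{\mathsf T}Af=Q_w^+(f)-\sum_v w(v)f(v)^2 \geq -\mu\|f\|^2,
    \qquad\text{where } \mu=1-L^{-1}+L^{-4}.
  \]
  Obtain $N$ from $-A$ by replacing its negative eigenvalues with zero. Then $N$
  and $N+A$ are positive semidefinite, and $\|N\| \leq \mu$. With $e_v$ denoting
  the standard basis vectors, put $z_v=N^{1/2}e_v$. We have
  \[
    \|z_v\|^2=N_{vv} \leq \|Ne_v\| \leq \|Ae_v\| \leq 2L^{-50}.
  \]
  The principal submatrix $N[R]$ is the Gram matrix of $(z_v)_{v \in R}$, so it
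  has the same norm as $\sum_{v \in R}z_vz_v^{\mathsf T}$. This sum has
  expectation $qN$. By Theorem~\ref{thm:tropp}, w.v.h.p.\ $\|N[R]\| \leq
  (1+L^{-2})q\mu$. Together with part~\ref{I1}, this gives, for all $f \in
  \R^R$,
  \[
    Q^+_{w[R]}(f) \geq \sum_{v \in R}w(v,R)f(v)^2-f^{\mathsf T}N[R]f
    \geq q\big(1-2L^{-4}-(1+L^{-2})\mu\big)\|f\|^2
    \geq \tfrac34qL^{-1}\|f\|^2 .
  \]

  For part~\ref{I3}, generate $R$ as the union of independent sets
  $B,P_1,P_1',\dots,P_{2L},P_{2L}'$, where $B$ is $L^{-29}$-random and the
  others are $r$-random. Here $r$ is defined by $(1-L^{-29})(1-r)^{4L}=1-q$, so
  that $L^{-27}/5 \leq r \leq L^{-27}$. We expose these sets in order and stop
  if one of the events below fails. Each of them holds w.v.h.p.

  First expose $B$, which satisfies part~\ref{I1}. Every $v \notin B$
  independently chooses a neighbour $h(v) \in B$, taking $b$ with probability
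  $w(v,b)/w(v,B)$. For $b \in B$, the \emph{cell} of $b$ consists of $b$ and the
  vertices that chose it. Its expected size is $(1+o(1))L^{29}$, so w.v.h.p.\
  all cells have between $L^{29}/2$ and $2L^{29}$ vertices. Given $B$ and $h$,
  the vertices outside $B$ lie in $R$ independently with probability at most
  $q$. So w.v.h.p.\ each cell has at most $4L^3$ vertices in $R \setminus B$.

  Next we run $2L$ rounds. In round $i$ we expose $P_i$, which satisfies
  part~\ref{I1}. Then we expose $P_i'$, and each $v \in P_i'$ independently
  \emph{picks} at most one edge $vu$ with $u \in P_i$, taking $vu$ with
  probability $w(v,u)/(2r)$. These probabilities sum to at most one. Thus, given
  $P_i$, the vertices $v \in V$ act independently, and $v$ picks $vu$ with
  probability $w(v,u)/2$ for each $u \in P_i$. In particular, w.v.h.p.\ no
  vertex lies in more than $L^2$ of the edges picked in this round.

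  Let $\mathcal P_0$ be the partition of $V$ into cells, and obtain $\mathcal
  P_i$ from $\mathcal P_{i-1}$ by merging parts that are joined by an edge
  picked in round $i$. Suppose that $\mathcal P_{i-1}$ has at least two parts,
  and let $X$ be one of them. By \eqref{eq:cuts}, $w(X,V \setminus X) \geq
  L^{29}/4$. Hence $w(P_i \cap X,V \setminus X)$ is a sum of independent terms
  in $[0,2]$ with mean at least $L^2/20$, and w.v.h.p.\ it is at least $L^2/40$.
  Given this, the probability that no vertex outside $X$ picks an edge into $X$
  is at most
  \[
    \prod_{v \notin X}\big(1-w(v,P_i \cap X)/2\big) \leq e^{-L^2/80}.
  \]
  So w.v.h.p.\ every part is merged with another, and the number of parts is at
  least halved. As $2^{2L}>e^L$, the partition $\mathcal P_{2L}$ has one part.

  Let $J$ be the graph on $R$ formed by the picked edges and the edges $vh(v)$
  with $v \in R \setminus B$. The vertices of $R$ in any one cell are joined by
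  a star in $J$, and the picked edges connect all cells. So $J$ is connected.
  Its maximum degree is at most $2L \cdot L^2+4L^3+1 \leq L^4$, and any spanning
  tree of $J$ is as required.
\end{proof}

\section{The Connecting Lemma}\label{sec:connect}

The proof follows that of the corresponding lemma in~\cite{Mu}. After a small
set is removed from an expander, most of what remains still has small diameter.

\begin{proof}[Proof of Lemma~\ref{lem:connect}]
  Let $R=X \setminus T$, $\psi=\phi/2=1/(24L)$, and $\ell=L^3$. Since $5L^{-6}
  \leq \psi$, we have $w(t,R) \geq \psi$ for all $t \in T$, and $w(Y,R \setminus
  Y) \geq \psi|Y|$ for all $Y \subseteq R$ with $|Y| \leq |R|/2$. Also $\psi|T|
  \leq w(T,R) \leq 5L^{-6}|R|$, so $|T|=O(L^{-5})|R|$.

  Let $I$ be a non-empty set of our pairs, and let $Y \subseteq R$ have size at
  most $2\ell|I|=O(L^{-2})|R|$. By Theorem~\ref{thm:haxell}, it suffices to join
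  some pair in $I$ by a path with between $1$ and $\ell$ interior vertices, all
  in $R \setminus Y$.

  Let $B \subseteq R \setminus Y$ be a largest set with $|B| \leq 2|R|/3$ and
  $w(B,R \setminus (Y \cup B)) \leq \psi|B|/4$. As $w(B,R \setminus B) \geq
  \psi|B|/2$, we get $\psi|B|/4 \leq w(B,Y) \leq 2|Y|$. Hence $|B| \leq
  192L|Y| \leq |R|/6$.

  Put $R'=R \setminus (Y \cup B)$. Every non-empty $B' \subseteq R'$ with $|B'|
  \leq |R'|/2$ satisfies $w(B',R' \setminus B')>\psi|B'|/4$, since otherwise $B
  \cup B'$ would contradict the choice of $B$. Thus $B'$ has at least
  $\psi|B'|/8$ neighbours in $R' \setminus B'$. It follows that in the support
  of $w[R']$ every ball of some radius $O(L^2)$ contains more than half of $R'$.
  Any two vertices of $R'$ are therefore joined by a path in $R'$ with at most
  $\ell$ vertices.

  We are done if both vertices of some pair in $I$ have a neighbour in $R'$. If
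  not, then at least $|I|$ vertices $t \in T$ have $w(t,Y \cup B) \geq \psi$,
  and
  \[
    \psi|I| \leq w(T,Y \cup B) \leq 5L^{-6} \cdot 193L \cdot 2\ell|I|
    =O(L^{-2})|I|,
  \]
  which is impossible for large $L$.
\end{proof}

\section{The Network Lemma}\label{sec:network}

We first find expanders that contain all dense parts of $W$. We then lead each
vertex of $S$ into one of them, and finally build a chain of switches in each
expander.

\begin{proof}[Proof of Lemma~\ref{lem:network}]
  Suppose that a non-empty set $A$ is minimal with $w(A,A)>2\phi|A|\log_2|A|$.
  Then $|A| \geq 2$, and for non-empty $Y \subseteq A$ with $|Y| \leq |A|/2$,
  minimality gives
  \[
    w(A,A) \leq 2\phi|Y|(\log_2|A|-1)+2\phi|A \setminus Y|\log_2|A|
    +2w(Y,A \setminus Y).
  \]
  Hence $w(Y,A \setminus Y) \geq \phi|Y|$, and $A$ is an expander. Let
  $X_1,\dots,X_m$ be a maximal family of disjoint expanders, let $X$ be their
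  union, and put $U=W \setminus X$. As $U$ contains no expander and
  $2\phi\log_2 e^L<1/4$,
  \begin{equation}\label{eq:U}
    w(A,A) \leq |A|/4 \qquad\text{for all } A \subseteq U .
  \end{equation}
  Each vertex of $X_j$ sends weight at least $\phi$ into $X_j$, so $|X_j| \geq
  \phi L^{90} \geq L^{80}$. Now let $S$ and $s_1,\dots,s_m$ be as in the
  statement. We use the following observation twice.

  \begin{claim}\label{cl:choice}
    Let $t \leq L^{10}$. Suppose that pairwise disjoint subsets of $W$, each of
    size at most $4L$, are divided into groups of $t$ sets. Then one can choose
    a set from each group so that their union $Y$ has $w(v,Y) \leq 4/t$ for all
    $v \in W$.
  \end{claim}
  \begin{proof}
    Choose uniformly and independently. Then $w(v,Y)$ is a sum of independent
    terms in $[0,4L^{-89}]$ with mean at most $2/t$, and Chernoff's inequality
    applies.
  \end{proof}

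  An \emph{access path} for $s \in S \cap U$ is a path from $s$ to $X \setminus
  S$ whose interior lies in $U \setminus S$.

  \begin{claim}\label{cl:access}
    One can choose $L^{10}$ access paths for each $s \in S \cap U$ so that no
    vertex outside $S$ lies on two of the chosen paths.
  \end{claim}
  \begin{proof}
    By the max-flow min-cut theorem, it suffices to show that if $S_0 \subseteq
    S \cap U$ and $Y \subseteq W \setminus S$ meets all access paths for the
    vertices of $S_0$, then $|Y| \geq L^{10}|S_0|$. Let $B$ be the set of
    vertices outside $S \cup Y$ that can be reached from $S_0$ by a path whose
    other vertices all avoid $S \cup Y$. Then $B \subseteq U$, and all
    neighbours of $B \cup S_0$ lie in $B \cup Y \cup S$. Thus $w(v,B \cup Y)
    \geq 3/4$ for all $v \in B \cup S_0$. By \eqref{eq:U}, we have $|B|/2 \leq
    w(B,Y) \leq 2|Y|$, and so
    \[
      \tfrac34|S_0| \leq w(S_0,B \cup Y) \leq 2L^{-11}|B \cup Y| \leq
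      10L^{-11}|Y| . \qedhere
    \]
  \end{proof}

  Apply Claim~\ref{cl:choice} to the last vertices of these paths, grouped by
  their first vertex. This selects one access path for each $s \in S \cap U$,
  and the selected paths are pairwise disjoint. Let $A$ consist of their last
  vertices together with $S \cap X$. Then $w(v,A) \leq 5L^{-10}$ for all $v \in
  W$.

  Fix $j$. Let $A_j=A \cap X_j$ if this set has even size, and let $A_j=(A \cap
  X_j) \setminus \{s_j\}$ otherwise. Write $|A_j|=2a+2$, where $a \geq 1$. From
  $\phi|A_j| \leq w(A_j,X_j) \leq 5L^{-10}|X_j|$ we get $|A_j| \leq
  60L^{-9}|X_j|$.

  Take a maximal family of disjoint even cycles of length at most $4L$ in $X_j
  \setminus A_j$, and let $Y$ be the union of their vertex sets. Suppose that
  $|Y| \leq \phi|X_j|/8$. Then $X'=X_j \setminus (A_j \cup Y)$ satisfies
  \[
    w(X',X') \geq \phi|X_j|-4|A_j \cup Y| \geq \phi|X_j|/4,
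  \]
  so the support of $w[X']$ has average degree at least $\phi L^{90}/4 \geq 16$.
  It contains a bipartite subgraph of minimum degree at least three, and hence
  an even cycle of length at most $2\log_2|X'|+2 \leq 4L$. This contradicts
  maximality. The family therefore has at least $\phi|X_j|/(32L) \geq aL^6$
  cycles. By Claim~\ref{cl:choice} with $t=L^6$, we can choose cycles
  $C_1,\dots,C_a$ from it such that $T=A_j \cup V(C_1) \cup \dots \cup V(C_a)$
  satisfies $w(v,T) \leq 5L^{-6}$ for all $v$.

  Label each $C_i$ as the cycle of a switch, and partition $T$ into pairs as
  follows. In each $C_i$, pair the two ends of every required rung. For each
  $i<a$, pair a terminal of $C_i$ with a terminal of $C_{i+1}$, using no
  terminal twice. Pair the remaining $4a-2(a-1)=|A_j|$ terminals with the
  vertices of $A_j$. The Connecting Lemma joins all these pairs by disjoint
  paths inside $X_j$.

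  Let $H_j$ be the union of these paths, the cycles $C_1,\dots,C_a$, and the
  selected access paths that end in $X_j$. This is a connected network. Its
  ports are the vertices of $A_j \cap S$ and the first vertices of those access
  paths. The networks $H_1,\dots,H_m$ are disjoint and have the required ports.
\end{proof}

\section{Balancing and covering}\label{sec:cover}

\begin{proof}[Proof of Lemma~\ref{lem:balance}]
  Let $A$ be the matrix of $w$, let $D$ be the diagonal matrix of its degrees,
  and put $M=(I-D^{-1}A)/2$. The absolute values in each row of $M$ sum to one,
  so $\|Mf\|_\infty \leq \|f\|_\infty$ for all $f$. Moreover, $M$ is
  self-adjoint for the inner product $f^{\mathsf T}Dg$. Since $2D(I-M)=D+A$ and
  \[
    f^{\mathsf T}Df/(4L) \leq Q_w^+(f)=f^{\mathsf T}(D+A)f \leq
    2f^{\mathsf T}Df,
  \]
  its eigenvalues lie in $[0,1-1/(8L)]$. Comparing norms, we obtain
  \[
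    \|M^tf\|_\infty \leq \min\{1,\ 2e^{L/2-t/(8L)}\}\|f\|_\infty,
    \qquad\text{and so}\qquad
    \sum_{t \geq 0}\|M^tf\|_\infty \leq 9L^2\|f\|_\infty .
  \]
  Let $g(v)=b(v)-w(v)$ and $y=\frac12\sum_{t \geq 0}M^tD^{-1}g$. Then
  $(D+A)y=g$ and $\|y\|_\infty \leq 18/L \leq 1/4$. The weighting
  $x(u,v)=w(u,v)(1+y(u)+y(v))$ lies between $w/2$ and $2w$, and its degree at
  $v$ is $w(v)+g(v)=b(v)$.
\end{proof}

Once the degrees are exactly equal, a path cover comes from matchings between
random layers. By choosing in advance which vertices may stay unmatched, we keep
the ends of the paths spread out.

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
  By \eqref{eq:restrict}, the Balancing Lemma applies to $w[V']$. It gives a
  weighting $x \leq 2w$ on $V'$ with all degrees equal to $1$. Let $N=L^{27}$
  and $\theta=1/N$. Put each vertex of $V'$ in one of $N$ layers $V_1,\dots,V_N$
  uniformly at random, and mark it with probability $\theta$, making all choices
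  independently. Let $V_i^-$ be the set of unmarked vertices in $V_i$, and let
  $F^*$ consist of $V_1$, $V_N$, and all marked vertices. As
  $\theta^3L^{100}=L^{19}$, Chernoff's inequality shows that w.v.h.p.
  \[
    x(v,V_i) \geq \theta-\theta^2/3
    \qquad\text{and}\qquad
    x(v,V_i^-) \leq \theta-2\theta^2/3
  \]
  for all $v \in V'$ and all $i$. Likewise, w.v.h.p.\ $w(v,F^*) \leq 8\theta$
  for all $v \in V$. Fix such an outcome.

  If $|i-j|=1$ and $Y \subseteq V_i^-$, then counting $x(Y,V_j)$ from both sides
  shows that $Y$ has at least $|Y|$ neighbours in $V_j$. By the theorems of Hall
  and of Mendelsohn and Dulmage, for each $i<N$ there is a matching between
  $V_i$ and $V_{i+1}$ that covers $V_i^- \cup V_{i+1}^-$. In the union of these
  matchings, each vertex has at most one neighbour in the previous layer and at
  most one in the next. So the union partitions $V'$ into paths. Every vertex
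  outside $F^*$ has degree two in it, and hence all ends lie in $F^*$.
\end{proof}

\section{Locally sparse graphs}\label{sec:local}

When the degrees are very uneven, equal weights on all edges are of no use.
Instead we find a suitable weighting for each test vector and combine these by
duality. The passage from one vector to many uses a random projection, as in the
cut-matching game of Khandekar, Rao, and Vazirani~\cite{KRV}.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
  Write $V=V(G)$, $\xi=\eps/6$, $\eta=\xi^2$, and $c=6/(\eta\delta)$. For large
  $C$ we can choose a large integer $L \geq 720\eta^{-2}\log n$ with $c \leq
  L^{-100}$.

  \begin{claim}\label{cl:expand}
    If $|X| \leq n/2$ and $|Y| \leq (1+\eta)|X|$, then $e(X,V \setminus Y) \geq
    \eta\delta|X|$.
  \end{claim}
  \begin{proof}
    Suppose not, and put $A=X \setminus Y$ and $B=Y \setminus X$. Then $X$ is
    non-empty and $|B| \leq |A|+\eta|X|$.

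    Assume first that $|A| \geq \xi|X|$. Both $e(A,X)$ and $e(A,V \setminus Y)$
    are at most $e(X,V \setminus Y)$. Hence $e(A,B) \geq
    \delta|A|-2\eta\delta|X| \geq (1-2\xi)\delta|A|$, while $|B| \leq
    (1+\xi)|A|$. Replace the larger of $A$ and $B$ by a random subset of size
    $m=\min\{|A|,|B|\} \geq 1$. The expected number of edges between the two
    sets is at least $(1-3\xi)\delta m>(1-\eps)\delta m$, a contradiction.

    Assume now that $|A|<\xi|X|$. Then $Z=X \cup Y$ has size at most
    $(1+2\xi)|X|$, and $e(Z,Z) \geq e(X,Y) \geq (1-\eta)\delta|X|$. A random
    subset $Z' \subseteq Z$ of size $|X|$ contains each edge of $G[Z]$ with
    probability at least $(1-2\xi)^2$. So for some choice we have $e(Z',Z') \geq
    (1-5\xi)\delta|Z'|>(1-\eps)\delta|Z'|$, again a contradiction.
  \end{proof}

  \begin{claim}\label{cl:flow}
    Let $b,b' \in [1-\eta/3,1+\eta/3]^V$ have equal sums. Then there is a matrix
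    with entries in $[0,c]$, vanishing on non-adjacent pairs, with row sums $b$
    and column sums $b'$.
  \end{claim}
  \begin{proof}
    Write $b(X)=\sum_{v \in X}b(v)$. By the max-flow min-cut theorem, we need
    $c\,e(X,X') \geq b(X)+b'(X')-b(V)$ for all $X,X' \subseteq V$. By symmetry,
    assume that $|X| \leq |X'|$. With $Y=V \setminus X'$, the right-hand side is
    $b(X)-b'(Y)$. If $|Y|>(1+\eta)|X|$, this is negative. If $|Y| \leq
    (1+\eta)|X|$ and $|X| \leq n/2$, then Claim~\ref{cl:expand} gives
    $c\,e(X,X') \geq 6|X| \geq b(X)$. If $|X|>n/2$, then $|Y| \leq \lfloor n/2
    \rfloor$, and Claim~\ref{cl:expand} for a subset of $X$ of size $\lfloor n/2
    \rfloor$ gives $c\,e(X,X') \geq 2n \geq b(X)$.
  \end{proof}

  Let $\mathcal W$ be the compact convex set of weightings supported on $G$ with
  all degrees equal to $1$ and all weights at most $c$. Fix $s \in \{1,-1\}$ and
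  write $Q^s_w$ for the form $Q^\pm_w$ with the sign of $s$. Let $\mathcal
  F=\R^V$ if $s=1$, and let $\mathcal F$ be the space of vectors with sum zero
  if $s=-1$.

  We first show that for every $g \in \mathcal F$ there is $w \in \mathcal W$
  with
  \begin{equation}\label{eq:one}
    Q_w^s(g) \geq \eta^2\|g\|^2/36 .
  \end{equation}
  Let $g'=g$ if $s=1$, and obtain $g'$ from $g$ by subtracting a median of its
  entries if $s=-1$. Then $\|g'\| \geq \|g\|$ and $Q^s_w(g')=Q^s_w(g)$. Choose
  $\chi \in \{-1,0,1\}^V$ with $\chi(v)g'(v)=|g'(v)|$ for all $v$, and with sum
  zero if $s=-1$. Claim~\ref{cl:flow} gives a matrix $A$ with row sums
  $1+\eta\chi/3$ and column sums $1+s\eta\chi/3$, and a matrix $A'$ with row
  sums $1-\eta\chi/3$ and column sums $1-s\eta\chi/3$. Then
  $w=(A+A'+A^{\mathsf T}+A'^{\mathsf T})/4$ belongs to $\mathcal W$.
  Lemma~\ref{lem:sign} with $\alpha=2\eta/3$ gives $4Q^s_w(g') \geq
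  \eta^2\|g'\|^2/9$, which implies \eqref{eq:one}.

  Next, let $M$ be a positive semidefinite matrix of trace one with range in
  $\mathcal F$. Write $M=\sum_if_if_i^{\mathsf T}$ with pairwise orthogonal $f_i
  \in \mathcal F$, and let $g=\sum_i \pm f_i$ with independent uniform signs.
  Then $\|g\|=1$. By Hoeffding's inequality, for each pair $u,v$ the bound
  \[
    \big(g(u)+sg(v)\big)^2 \leq 10\log n\sum_i\big(f_i(u)+sf_i(v)\big)^2
  \]
  fails with probability at most $2n^{-5}$. Fix signs for which it holds for all
  pairs. The weighting $w$ from \eqref{eq:one} then satisfies
  \[
    \sum_iQ^s_w(f_i) \geq \frac{\eta^2}{360\log n} \geq \frac2L .
  \]
  The left-hand side is bilinear in $w$ and $M$. By the minimax theorem, a
  single $w_s \in \mathcal W$ satisfies this bound for all $M$. In particular,
  $Q^s_{w_s}(f) \geq 2L^{-1}\|f\|^2$ for all $f \in \mathcal F$.

  The weighting $w=(w_1+w_{-1})/2$ satisfies \ref{W1}--\ref{W3}. Taking $f$ to
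  be the indicator function of $X$ minus $|X|/n$, we also get $w(X,V \setminus
  X)=Q^-_w(f) \geq |X||V \setminus X|/(nL)$, which implies \ref{W4}. So $w$ is
  good, and Theorem~\ref{thm:weighted} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:H}]
  Since $H$ contains a cycle, the usual probabilistic construction of graphs of
  large girth shows that $d_H(n) \geq n^c$ for some $c=c(H)>0$ and all large
  $n$. In an $H$-free graph, $e(X,Y) \leq d_H(n)|X|$ for all equal or disjoint
  sets $X$ and $Y$ with $|X|=|Y| \leq n/2$. The first assertion thus follows
  from Theorem~\ref{thm:local} with $(1+\eps)d_H(n)$ (as $\delta$) and
  $\eps/(1+\eps)$ (as $\eps$).

  Both $2\ex(m,H)/m$ and $z(m,H)/m$ are at most $(1+o(1))\sqrt{(t-1)m}$ for
  $H=K_{2,t}$, by the theorem of K\H{o}v\'ari, S\'os, and Tur\'an~\cite{KST}.
  Both are at most $(1+o(1))m^{2/3}$ for $H=K_{3,3}$, by a theorem of
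  F\"uredi~\cite{FuUpper}. This gives the stated upper bounds. The constructions
  of F\"uredi~\cite{FuLower} and Brown~\cite{Brown} give $H$-free graphs whose
  minimum degrees asymptotically attain these values, for a sequence of orders
  $m$ whose consecutive ratios tend to one. Passing to random induced subgraphs
  gives such graphs for all large $m$. The disjoint union of two of them, of
  orders $\lfloor n/2 \rfloor$ and $\lceil n/2 \rceil$, is $H$-free and not
  Hamiltonian.
\end{proof}

\end{document}
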